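\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{theo}[lemma]{Theorem}
\newtheorem{prop}[lemma]{Proposition}
\newtheorem{cor}{Corollary}
\newtheorem{hyp}{Hypothesis}
\theoremstyle{definition}
\newtheorem{defi}{Definition}
\newtheorem{obs}{Observation}
\newcommand{\E}{\mathbf E}
\newcommand{\cP}{\mathcal P}
\newcommand{\cS}{\mathcal S}
\newcommand{\cT}{\mathcal T}
\newcommand{\cG}{\mathcal G}
\newcommand{\eps}{\varepsilon}

\title{Phase Transitions in Constraint Satisfaction\\ over Arbitrary Finite Domains}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The random constraint satisfaction problems with a sharp threshold have been classified for Boolean variables, and for a few families over larger domains. We describe how satisfiability is lost for every finite domain, every arity and every distribution on relations.

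Each model has finitely many \emph{phases}, the stable fixed points of an explicit finite-dimensional map, and each phase survives up to a critical density. Away from boundedly many densities, a random instance is with high probability satisfiable if and only if some surviving phase accepts all its short cycles. This yields a formula for the limiting probability of satisfiability, a characterization of the models with a sharp threshold, and a single linear-time procedure that predicts satisfiability with arbitrarily small error. As in Friedgut's theorem, the critical densities are allowed to depend on the number of variables.
\end{abstract}

\section{Introduction}

Why should a random problem fail to have a sharp threshold? The question entered complexity theory through the proposal of Cheeseman, Kanefsky and Taylor \cite{CKT} that hard instances gather at phase transitions. Istrate \cite{Ist00} examined this proposal for Boolean constraints in clausal form. He found NP-complete problems with coarse thresholds, but observed that one very simple procedure predicts all of them with constant probability of success. He asked what happens for general Boolean relations, and over larger domains.

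The standard setting for these questions is due to Molloy \cite{Mol} and to Creignou and Daud\'e \cite{CD1}.

\begin{defi}
A \emph{model} consists of a finite domain $D$, an arity $k\ge2$, a set $S$ of relations $R\subseteq D^k$, and a probability distribution $\mu$ with support $S$. A \emph{constraint} applies a relation of $S$ to a $k$-tuple of distinct variables. An \emph{instance} is a finite set of constraints, and a \emph{solution} is an assignment of values in $D$ that satisfies all of them.
\end{defi}

A sparse random instance contains any given cycle with probability bounded away from $0$ and $1$. An unsatisfiable unicyclic instance therefore makes the threshold coarse, as odd cycles do for $2$-coloring. One might hope that nothing else can go wrong.

\begin{hyp}\label{hyp}
If all trees and unicyclic instances are satisfiable, and no constant assignment satisfies every relation, then the threshold is sharp.
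\end{hyp}

For $|D|=2$ this was proved by Istrate \cite{Ist05} and by Creignou and Daud\'e \cite{CD2}, using the theorem of Friedgut \cite{Fri}. For larger domains it is false \cite{Mol,HM}, and Molloy left open which models have sharp thresholds. The closest work to ours is that of Hatami and Molloy \cite{HM}. They settled the $(d,k,t)$-model and homomorphisms to connected graphs and hypergraphs, and they found the possible causes of coarseness when $|D|=3$ and $k=2$. Recent work proves that the threshold location converges for $k$-SAT \cite{Car,OAI} and for NAE-$k$-SAT \cite{Zak}. It concerns Boolean problems already known to have sharp thresholds.

We treat all models, and we determine the whole limiting satisfiability curve in terms of finitely many critical densities. The reason Hypothesis~\ref{hyp} fails is that solutions come in several macroscopic kinds. Each kind restricts the values that a typical variable can take, and a satisfiable cycle may be incompatible with every kind that is still available. We show that there are only finitely many kinds, that they are the stable fixed points of arc consistency on a random tree, and that this mechanism accounts for every coarse threshold at linear density. The algorithmic observation of \cite{Ist00} then extends to all finite domains, with success probability close to one.

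Several ingredients have known sources. The recursion we use is known in statistical physics as warning propagation \cite{MM}. The relation between its stability and the subcriticality of perturbations was studied in \cite{CLR}, and the question whether a solution of such a recursion is a function of the tree in \cite{AB}. Fixing the values of a few random variables is a familiar device from \cite{Fri,AF}. Proposition~\ref{local} in the Appendix is a rooted version of Friedgut's theorem, and we prove it in the form we need. The main new step is Proposition~\ref{product}, which shows that the possible values of a random set of variables form a finite union of product sets.

\section{Preliminaries}

Give each possible constraint on the variables $x_1,\dots,x_n$ an independent exponential arrival time, with rate $\mu(R)n^{1-k}$ if its relation is $R$. The random instance $\Phi_n(c)$ consists of the constraints that have arrived by time $c$. There are about $cn$ of them. Relations of smaller arity are included by adding dummy coordinates.

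\begin{defi}
The model has a \emph{sharp threshold} if there is a sequence $c(n)$, bounded away from $0$ and $\infty$, such that for every $\eps>0$ the probability that $\Phi_n((1-\eps)c(n))$ is satisfiable tends to $1$, and the probability that $\Phi_n((1+\eps)c(n))$ is satisfiable tends to $0$. Otherwise the threshold is \emph{coarse}.
\end{defi}

An instance is a \emph{tree}, or is \emph{unicyclic}, if its variable--constraint incidence graph is. A \emph{cycle} of length $\ell\ge2$ is a unicyclic instance with $\ell$ constraints, all lying on the circuit.

Let $T$ be the following random rooted tree. For each $R\in S$ and each position $i\le k$, the root lies in position $i$ of a Poisson number of $R$-constraints, with mean $c\mu(R)$. The other variables of these constraints are its \emph{children}, and they are the roots of independent copies of $T$. We write $T_w$ for the subtree at $w$, and $\cT$ for the probability space of such trees.

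Let $\cP$ be the Poisson process of \emph{decorated cycles}. It contains a Poisson number of cycles of each isomorphism type $h$, with mean $|\mathrm{Aut}\,h|^{-1}\prod_{e\in h}c\mu(R_e)$, and each variable $u$ of each cycle carries an independent copy $T_u$ of $T$.

Call $x_1,\dots,x_r$ the \emph{roots} of $\Phi_n(c)$. The \emph{$t$-view} is the isomorphism type of the set of constraints within distance $t$ of a root or of a cycle of length at most $t$. By standard Poisson approximation \cite{JLR}, it converges in total variation to the $t$-view of $(\cP,T_1,\dots,T_r)$, where the $T_i$ are independent copies of $T$.

Given subsets $A_j\subseteq D$ for the positions $j\ne i$, let $R_i((A_j)_j)$ be the set of $i$-th entries of those tuples of $R$ whose $j$-th entries lie in $A_j$. Sets attached to the children of a variable $u$ determine a set at $u$ by \emph{arc consistency}:
\begin{equation}\label{ac}
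A_u=\bigcap_{e\text{ below }u}(R_e)_{i(e)}\bigl((A_w)_{w\in e\setminus u}\bigr).
\end{equation}
Here $i(e)$ is the position of $u$ in $e$, and an empty intersection equals $D$. Let $\Psi_c(\pi)$ be the law of the set at the root when the children carry independent sets of law $\pi$. Explicitly,
\begin{equation}\label{psi}
\Psi_c(\pi)\{A':A'\supseteq A\}=\exp\Bigl(-c\sum_{R,i}\mu(R)\Pr[R_i(A_1,\dots,A_{k-1})\not\supseteq A]\Bigr),
\end{equation}
where the $A_j$ are independent with law $\pi$.

A \emph{fixed point} is a law $\pi$ with $\Psi_c(\pi)=\pi$ and $\pi(\emptyset)=0$. Its support $\cS$ contains $D$ and is closed under intersections and under the maps $R_i$. The smallest member $B$ of $\cS$ is the \emph{base} of $\pi$. For $f:\cS\to\mathbb R$ put
\[
(Lf)(A)=\E\sum_{w}f(A^{w\leftarrow A}).
\]
The sum is over the children of the root, and $A^{w\leftarrow A}$ is the set at the root when $w$ carries $A$ and the other children carry independent sets of law $\pi$. On functions modulo constants, $L$ is the transpose of the derivative of $\Psi_c$ at $\pi$, taken within the laws supported on $\cS$. Let $\rho(\pi)$ be its spectral radius on that space, with $\rho=0$ if $\cS=\{D\}$.

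\begin{defi}
A \emph{phase} at density $c$ is a fixed point $\pi$ with $\rho(\pi)<1$.
\end{defi}

\begin{defi}
A nonempty set $B\subseteq D$ is \emph{closed} if $B=\bigcap_{R,i}R_i(B,\dots,B)$. It is \emph{safe} if every cycle has a solution with all its values in $B$.
\end{defi}

The base of a fixed point is closed. Indeed, it is contained in each $R_i(B,\dots,B)\in\cS$, and it is itself an intersection of sets $R_i(A_1,\dots,A_{k-1})$ with all $A_j\supseteq B$. Safety is decidable: the projections of the relations $R\cap B^k$ to pairs of positions generate a finite semigroup of binary relations, and a cycle has a solution in $B$ exactly when the corresponding product meets the diagonal.

\section{Main result}

\begin{figure}[ht]
\centering
\fbox{\parbox{0.9\textwidth}{\small
\textbf{Procedure} TEST$_{\ell,t}(\Phi;a_1,\dots,a_r)$
\begin{enumerate}\itemsep0pt
\item Let $Z$ consist of $x_1,\dots,x_r$ and the variables of the cycles of length at most $\ell$. Set aside the constraints of these cycles. If the depth-$t$ neighborhoods of the variables of $Z$ are not disjoint trees, return FALSE.
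\item For each live phase $\pi$, put independent sets of law $\pi$ at depth $t$, and compute the sets $A_z$, $z\in Z$, by \eqref{ac}. If $a_i\in A_{x_i}$ for all $i$, and each of the cycles has a solution with values in the sets $A_z$, return TRUE.
\item Return FALSE.
\end{enumerate}}}
\caption{The procedure TEST.}\label{fig}
\end{figure}

\begin{theo}\label{main}
For every model there is a finite set $E\subset(0,\infty)$ with the following properties.
\begin{description}
\item[a.] Over each interval $J$ of $(0,\infty)\setminus E$, the phases form finitely many analytic curves $\pi_j(c)$, each of constant support. For each phase $\pi_j(c)$ there is an almost surely unique measurable map $V_j:\cT\to2^D$ such that $V_j(T)$ has law $\pi_j(c)$ and the sets $V_j(T_u)$ satisfy \eqref{ac}.

\item[b.] Every sequence of values of $n$ has a subsequence along which the following holds. Each curve has a \emph{critical density} $c_j\in[\inf J,\sup J]$. Let $c\in J$ differ from all the $c_j$, and call $\pi_j(c)$ \emph{live} if $c<c_j$. Then for all $r\ge0$ and $a_1,\dots,a_r\in D$, the procedure of Figure~\ref{fig} decides whether $\Phi_n(c)$ has a solution with $x_1=a_1,\dots,x_r=a_r$. Its probability of error tends to $0$ as $n\to\infty$, then $t\to\infty$, then $\ell\to\infty$.

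\item[c.] Say that phase $j$ \emph{rejects} a decorated cycle if the cycle has no solution giving each variable $u$ a value in $V_j(T_u)$. Let $\Lambda_M(c)$ be the expected number of cycles of $\cP$ rejected by at least one phase in the set $M$. In the situation of b., $\Lambda_M(c)$ is finite for every set $M$ of live phases, and
\[
\Pr[\Phi_n(c)\text{ is satisfiable}]\longrightarrow\sum_{\emptyset\ne M\subseteq\{\text{live phases}\}}(-1)^{|M|+1}e^{-\Lambda_M(c)}.
\]
\end{description}
\end{theo}

The set $E$, the phases and the numbers $\Lambda_M$ are determined by \eqref{ac} and do not involve $n$. All remaining information about the model lies in the finitely many numbers $c_j$. For fixed $\ell$ and $t$, TEST runs in linear expected time once it is given the live phases. Thus, away from boundedly many densities, satisfiability can be predicted in linear time with arbitrarily small error, whatever the worst-case complexity of the problem.

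For a closed set $B$, and along a subsequence as in b., define $c_B$ as follows. It is the supremum of the densities at which, with limiting probability bounded away from zero uniformly in $N$, some solution gives each value of $B$ to $N$ prescribed variables. (The supremum of the empty set is $0$.)

\begin{cor}\label{class}
Suppose that every tree is satisfiable and that no constant assignment satisfies all the relations. The threshold is sharp if and only if, along every such subsequence,
\[
\max\{c_B:B\text{ closed and safe}\}=\max\{c_B:B\text{ closed}\}.
\]
In particular:
\begin{enumerate}
\item If every closed set is safe, the threshold is sharp.
\item If no closed set is safe, the threshold is coarse.
\item If there is only one closed set, the threshold is sharp exactly when every unicyclic instance is satisfiable.
\end{enumerate}
\end{cor}

The two assumptions only exclude the models with no transition at linear density. A closed singleton gives a constant solution, so item 3 contains the Boolean theorem of \cite{Ist05,CD2}. For homomorphisms to a connected graph with at least one edge and no loops, the only closed set is the vertex set, and it is safe exactly when the graph has a triangle. This recovers the criterion of \cite{HM}.

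\begin{obs}
The comparison of critical densities cannot be replaced by a condition on $S$ alone. Here is an example of the kind found in \cite{Mol,HM}. Let $D=\{1,2,3\}\cup\{4,5\}$ and $k=2$, with two relations, red and blue. Both allow the unequal pairs in $\{1,2,3\}$. Red also allows $(4,5)$ and $(5,4)$, and blue allows all of $\{4,5\}^2$. A connected instance is satisfiable if and only if it is $3$-colorable or its red part is bipartite.

If $\mu(\text{red})=1/2$, the second option disappears from the giant component at $c=1$. The threshold is then that of $3$-colorability, which is sharp \cite{AF}. If $\mu(\text{red})=1/6$ and $2.72<c<3$, only the second option remains for the giant component. The relevant phase has $V(T)=\{4,5\}$ for infinite $T$ and $V(T)=D$ for finite $T$. The probability of satisfiability tends to
\[
\exp\Bigl(-\sum_{\ell\ge3\text{ odd}}\frac{(c/3)^\ell}{2\ell}\bigl(1-(1-\beta)^\ell\bigr)\Bigr)\in(0,1),
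\qquad\text{where }\beta=1-e^{-2c\beta}>0.
\]
\end{obs}

\section{Proof}

\subsection*{a. The phases}

Let $\pi$ be a fixed point with support $\cS$ and base $B$. Consider a downward path $u_0,\dots,u_t$ in $T$, and give the other children of $u_0,\dots,u_{t-1}$ independent sets of law $\pi$. Call the path \emph{sensitive} if \eqref{ac} produces different sets at $u_0$ according as $u_t$ carries $B$ or $D$. By monotonicity, if the path is not sensitive then all members of $\cS$ at $u_t$ produce the same set at $u_0$.

With $f(A)=|A|$, the expected number of sensitive paths of length $t$ from the root is at most $(L^tf)(D)-(L^tf)(B)$. So for a phase there are $C$ and $\theta<1$ with
\begin{equation}\label{sens}
\E\,\#\{\text{sensitive paths of length $t$ from the root}\}\le C\theta^t.
\end{equation}

Call a random labeling of $T$ by sets \emph{$\pi$-stationary} if it satisfies \eqref{ac} everywhere and, for every $t$, given the first $t$ levels of $T$, the sets at depth $t$ are independent with law $\pi$. Such a labeling exists by Kolmogorov's extension theorem.

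\begin{lemma}\label{endo}
For a phase $\pi$ there is a measurable map $V$ such that every $\pi$-stationary labeling equals $V(T)$ at the root, almost surely. The set computed from independent sets of law $\pi$ at depth $t$ equals $V(T)$ with probability tending to $1$ as $t\to\infty$.
\end{lemma}

\begin{proof}
Fix $A$, and consider the conditional probability, given the first $t$ levels, that the root carries $A$. It is the same for all $\pi$-stationary labelings. By the Efron--Stein inequality and \eqref{sens}, the expected conditional variance of this event is at most $C\theta^t$. The conditional probabilities therefore converge almost surely to a $\{0,1\}$-valued function of $T$. Both claims follow.
\end{proof}

The increasing functions on $\cS$, modulo constants, form a closed pointed cone with nonempty interior, and $L$ preserves this cone. By the Perron--Frobenius theorem for cones \cite{Bir}, if $\rho=\rho(\pi)>0$ there is an increasing $f$ such that
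\begin{equation}\label{pf}
f(B)<f(D)\qquad\text{and}\qquad Lf-\rho f\text{ is constant}.
\end{equation}

\begin{lemma}\label{finite}
There is a finite set $E$ outside which no fixed point has $\rho=1$, and over whose complementary intervals the phases form finitely many analytic curves of constant support.
\end{lemma}

\begin{proof}
There are finitely many possible supports, so fix one. By \eqref{psi} and M\"obius inversion, the set of pairs $(c,\pi)$ with $\pi$ a fixed point of this support and $\rho(\pi)=1$ is definable in the real exponential field. So is the corresponding set with $\rho(\pi)<1$. This structure is o-minimal \cite{Wil}, so definable sets admit definable choice and decompose into finitely many $C^1$ cells \cite{vdD}.

Suppose $\rho=1$ occurs for infinitely many $c$. Then it occurs along a $C^1$ curve $\pi(c)$. At a point of this curve take $f$ as in \eqref{pf}, and differentiate $\langle f,\pi(c)\rangle=\langle f,\Psi_c(\pi(c))\rangle$ with $f$ held fixed. The terms containing $\pi'(c)$ cancel, leaving
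\[
0=\sum_{R,i}\mu(R)\,\E\bigl[f(A_0\cap R_i(A_1,\dots,A_{k-1}))-f(A_0)\bigr],
\]
where the $A_j$ are independent with law $\pi$. No term is positive. Moreover, $B$ is reached from $D$ by successively intersecting with sets $R_i(A_1,\dots,A_{k-1})$, all intermediate sets lying in $\cS$. Since $f(B)<f(D)$, some term is negative, which is a contradiction.

By the inverse function theorem, a phase is isolated among the fixed points with its support and density. A discrete definable set is finite. Cell decomposition now gives finitely many continuous curves over finitely many intervals, and the implicit function theorem makes them analytic.
\end{proof}

These two lemmas prove part a. We also need to know how a solution of \eqref{ac} reacts to the deletion of constraints.

Give the constraints of $T$ independent uniform marks in $[0,1]$. Let $T^\eps$ be the component of the root after deleting the constraints with mark less than $\eps$. It is the random tree of density $(1-\eps)c$. Let $T^{\eps,t}$ be obtained by making these deletions in the first $t$ levels only. Its law is absolutely continuous with respect to that of $T$.

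Let $V$ be a measurable map with nonempty values such that the sets $V(T_u)$ satisfy \eqref{ac}. Its law $\pi$ is a fixed point. The set $V(T^{\eps,t})$ increases with $\eps$ and $t$, and has law $\Psi_{(1-\eps)c}^t(\pi)$. Let $V^\eps\supseteq V(T)$ be its limit as $t\to\infty$. The sets $V^\eps$ lie in $\cS$ and satisfy \eqref{ac} on $T^\eps$.

\begin{lemma}\label{thin}
\begin{enumerate}
\item If $\Pr[V^\eps\ne V(T)]\to0$ as $\eps\to0$, then $\rho(\pi)\le1$.
\item Let $V=V_j^c$ belong to the phase $\pi_j(c)$, and let $c'=(1-\eps)c$. Then $V^\eps=V_j^{c'}(T^\eps)$ for all small $\eps$, uniformly for $c$ in compact subsets of $J$.
\end{enumerate}
\end{lemma}

\begin{proof}
1. Suppose $\rho>1$. Take $f$ as in \eqref{pf} and put $z_\eps=\E[f(V^\eps)-f(V(T))]$. With positive probability $V(T)=B$ and all constraints at the root are deleted, so $z_\eps>0$.

For a child $w$, let $\mathcal E_w$ be the event that no constraint at the root is deleted and that $V^\eps$ agrees with $V$ at all the other children. The events $\mathcal E_w\cap\{V^\eps\ne V\text{ at }w\}$ are disjoint. Hence
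\[
z_\eps\ge\sum_{A\subsetneq A'}\Pr[V(T)=A,\,V^\eps=A']\,G_\eps(A,A'),
\]
where
\[
G_\eps(A,A')=\E\sum_w\mathbf 1_{\mathcal E_w}\bigl(f(A^{w\leftarrow A'})-f(A^{w\leftarrow A})\bigr)\ge0,
\]
the other children carrying their sets $V$. As $\eps\to0$, $G_\eps(A,A')$ tends to $\rho(f(A')-f(A))$. There are finitely many pairs, so for small $\eps$ we get $z_\eps\ge\frac{1+\rho}2z_\eps$. This is impossible.

2. Since $\rho<1$, the maps $\Psi_{c'}$ with $c'$ near $c$ are contractions near $\pi_j(c)$ in a suitable norm. So $\Psi_{c'}^t(\pi_j(c))\to\pi_j(c')$, and compactness makes the required closeness uniform. The sets $V^\eps$ thus form a $\pi_j(c')$-stationary labeling of $T^\eps$. Apply Lemma~\ref{endo}.
\end{proof}

Applying item 2 repeatedly gives $V_j^{c'}(T^\eps)\supseteq V_j^c(T)$ for all $c'<c$ in $J$. Write $\Lambda_j=\Lambda_{\{j\}}$. This is a sum, over types of cycles, of continuous nondecreasing functions of $c$. For each curve, add to $E$ the point, if there is one, at which $\Lambda_j$ becomes infinite. Then on each interval $J$, every $\Lambda_j$ is either identically infinite, or finite and continuous.

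\subsection*{b. Satisfiability}

\paragraph{Step 1: Passing to the limit.}
For $a\in D^r$, let $f_{n,a}$ be the indicator that the instance has a solution with $x_i=a_i$ for $i\le r$. The functions $c\mapsto\E f_{n,a}(\Phi_n(c))$ are nonincreasing. By Helly's theorem we may pass to a subsequence along which all of them converge pointwise, to limits $q_a$. Call $c\notin E$ \emph{good} if every $q_a$ is continuous at $c$. All but countably many densities are good.

Fix a good $c$ and $\delta>0$. For an independent instance $\Phi'_n(s)$, put
\[
g_n(\Phi)=\frac1\delta\int_0^\delta\E f_{n,a}(\Phi\cup\Phi'_n(s))\,ds.
\]
Then $\E|f_{n,a}-g_n|\le q_a(c)-q_a(c+\delta)+o(1)$. Let $p_e$ be the probability that the constraint $e$ is present, and let $D_eg$ be the difference between the values of $g$ with and without $e$. Russo's formula gives
\[
\sum_ep_e\E|D_eg_n|\le\frac{c+o(1)}\delta\int_0^\delta\Bigl|\frac d{ds}\E f_{n,a}(\Phi_n(c+s))\Bigr|\,ds\le\frac{c+o(1)}\delta .
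\]
By Proposition~\ref{local}, $f_{n,a}$ is therefore approximated arbitrarily well by functions of a $t$-view, with $t$ independent of $n$.

Views take countably many values. Along a further subsequence, the approximating functions converge pointwise, and as the error tends to $0$ their limits form a Cauchy sequence in $L^1$. We obtain measurable $\{0,1\}$-valued functions
\[
y=y_\cP\bigl((T_1,a_1),\dots,(T_r,a_r)\bigr),\qquad r\ge0,
\]
to which the $f_{n,a}$ \emph{converge locally}. By this we mean that $\Pr[f_{n,a}\ne\varphi]\to\Pr[y\ne\varphi]$ for every $\{0,1\}$-valued function $\varphi$ of a view.

Call a pair $(T,a)$ a \emph{pin}, and call a list $X$ of pins \emph{admissible} if $y(X)=1$.

\begin{lemma}\label{rules}
The following hold almost surely.
\begin{description}\itemsep2pt
\item[(Y1)] $y$ is symmetric in the pins, and $y(X)=\max_a y(X,(T,a))$.
\item[(Y2)] $y(X,(T,a))=\max_\tau y\bigl(X,(T_w,\tau(w))_w\bigr)$. Here $\tau$ ranges over the assignments to the children $w$ of the root that, together with $a$, satisfy the constraints at the root. An empty maximum is $0$.
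\item[(Y3)] For all $a\in D^r$,
\[
\lim_{\eps\to0}\sup_t\Pr\bigl[y((T_i^{\eps,t},a_i)_i)\ne y((T_i,a_i)_i)\bigm|\cP\bigr]=0 .
\]
\item[(Y4)] For an additional decorated cycle $U$, $y_{\cP+U}(X)=\max_\tau y_\cP\bigl(X,(T_u,\tau(u))_{u\in U}\bigr)$, where $\tau$ ranges over the solutions of the cycle.
\end{description}
\end{lemma}

\begin{proof}
Approximation by functions of views remains valid under any law contiguous to that of $\Phi_n(c)$. So identities and inequalities between the values of the $f_{n,a}$ on such instances pass to the limit. This gives (Y1) at once.

For (Y2), condition on the relations and positions of the constraints at the last root, remove these constraints, and make their other variables roots. With probability $1-o(1)$ these variables are distinct and new. The resulting instance is $\Phi_n(c)$ conditioned on one variable being isolated, an event whose probability is bounded below.

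For (Y4), add a copy of the cycle on random variables. Up to an error $o(1)$ in total variation, the new law has density proportional to the number of copies of that cycle. This number is bounded in $L^2$.

For (Y3), explore $t$ levels from the roots, deleting each encountered constraint that arrived after time $(1-\eps)c$. Call the result $\Phi^{\eps,t}$. Its density with respect to $\Phi_n(c)$ converges in law to a variable of mean one, so it is contiguous. Also
\begin{equation}\label{sandwich}
\Phi_n((1-\eps)c)\subseteq\Phi^{\eps,t}\subseteq\Phi_n(c).
\end{equation}
Thus the probability in (Y3) has expectation at most $q_a((1-\eps)c)-q_a(c)$. By (Y1) and (Y2), deleting constraints in the first $t$ levels can only increase $y$. The probability is therefore monotone in $t$ and in $\eps$, and (Y3) follows by monotone convergence.
\end{proof}

\paragraph{Step 2: The admissible lists form a finite union of products.}
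In this step we fix a value of $\cP$ for which (Y1)--(Y3) hold, and we assume $y(\emptyset)=1$.

A measurable set $K\subseteq\cT\times D$ is a \emph{clique} if, for every $r$, almost every list of $r$ pins from $K$ is admissible. We identify $K$ with the map $T\mapsto\{a:(T,a)\in K\}$, and we ignore null sets. The empty set is a clique, and increasing unions of cliques are cliques. So every clique lies in a maximal one.

We first show how long admissible lists produce cliques. Let $\cG$ be a countable algebra generating the $\sigma$-field of $\cT$. We may require it to contain any finitely many prescribed sets. Let $\mathcal Z_r$ be the countable algebra on $\cT^r$ generated by the products of sets of $\cG$ and by the sets $N_a=\{(T_i)_i:y((T_i,a_i)_i)=0\}$, $a\in D^r$.

Call a sequence of lists $W_m$ with $|W_m|\to\infty$ \emph{spread} if for all $r$ and $\gamma>0$ there is $\eta>0$ with the following property. For each $Z\in\mathcal Z_r$ of measure at most $\eta$ and all large $m$, at most a fraction $\gamma$ of the $r$-tuples of distinct members of $W_m$ have their trees in $Z$.

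\begin{lemma}\label{limit}
Suppose $(W_m)$ is spread and all sublists of each $W_m$ are admissible. Along a subsequence, the empirical measures of the $W_m$ converge on the sets $G\times\{a\}$, $G\in\cG$, to an absolutely continuous probability measure $\nu$. The set where the density of $\nu$ is positive is a clique.
\end{lemma}

\begin{proof}
A diagonal argument gives a finitely additive limit. By the case $r=1$ of spreadness, it is uniformly small on small sets, so it extends to an absolutely continuous measure.

Fix $a\in D^r$, and approximate $N_a$ by a finite union $Q$ of products of sets of $\cG$. The fraction of $r$-tuples of $W_m$ with trees in $Q$ and values $a$ tends to $\nu^r(Q\times\{a\})$. All these tuples are admissible, so their trees lie in $Q\setminus N_a$. As the measure of $Q\triangle N_a$ tends to $0$, spreadness gives $\nu^r(Q\times\{a\})\to0$, and absolute continuity gives $\nu^r((N_a\setminus Q)\times\{a\})\to0$. Hence $\nu^r(N_a\times\{a\})=0$.
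\end{proof}

\begin{lemma}\label{maximal}
Every maximal clique $V$ is the map $V_j$ of a phase.
\end{lemma}

\begin{proof}
Let $\widehat V(T)$ be the set obtained from \eqref{ac} when each child $w$ carries $V(T_w)$. By (Y2), $V\cup\widehat V$ is a clique. So $\widehat V\subseteq V$.

Next take independent trees $T_1,T_2,\dots$, and choose $a_i$ uniformly from $V(T_i)$ whenever this set is nonempty. For each $m$, the chosen pins with $i\le m$ form an admissible list. Use (Y1) to give values to the remaining roots with $i\le m$. Then use (Y2) to replace each pin with even $i$ by pins at its children. Call the resulting admissible list $W_m$.

The trees of $W_m$ form an initial segment of a sequence of independent copies of $T$, and $|W_m|/m$ tends to a positive constant. By the strong law for $U$-statistics, $(W_m)$ is almost surely spread. Apply Lemma~\ref{limit}, with the sets $\{T:a\in V(T)\}$ included in $\cG$, to get $\nu$ and a clique $K$.

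The $\cT$-marginal of $\nu$ is the law of $T$, so $K(T)\ne\emptyset$ almost surely. The pins with odd $i$ show that $K\supseteq V$, and maximality gives $K=V$. So $V$ has nonempty values, and along the subsequence only $o(m)$ pins of $W_m$ lie outside $V$. It follows that $a_i\in\widehat V(T_i)$ for all but $o(m)$ even $i\le m$. By the law of large numbers, $V\subseteq\widehat V$. Thus $V$ satisfies \eqref{ac}, and its law $\pi$ is a fixed point.

Finally let $V^+=\bigcap_{\eps>0}V^\eps$. Consider independent marked trees $T_1,\dots,T_r$. If $a_i\in V^+$ for each of them, then $a_i\in V(T_i^{\eps,t})$ for every $\eps>0$ and all large $t$. Since $V$ is a clique, $y((T_i^{\eps,t},a_i)_i)=1$ for such $\eps$ and $t$. By (Y3), $y((T_i,a_i)_i)=1$ almost surely on this event.

Hence $\{(T,a):\Pr[a\in V^+\mid T]>0\}$ is a clique containing $V$, and maximality gives $V^+=V$. Lemma~\ref{thin} now gives $\rho(\pi)\le1$, and $c\notin E$ gives $\rho(\pi)<1$. Lemma~\ref{endo} identifies $V$ with the map of this phase.
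\end{proof}

It remains to exclude admissible pins that belong to no clique. The idea is that a departure from a phase cannot be passed down the tree along a single path. It must branch, and its branches then form a new clique.

\begin{prop}\label{product}
For almost every list $X$ of pins, $X$ is admissible if and only if there is a phase $j$ such that $V_j$ is a clique and contains every pin of $X$.
\end{prop}

\begin{proof}
The ``if'' direction is the definition of a clique. Let $\mathcal A$ be the finite set of phases whose maps are cliques. It is nonempty by Lemma~\ref{maximal}. Suppose that $X=((T_i,a_i))_i$ is admissible but lies in no $V_j$ with $j\in\mathcal A$.

By (Y2) and K\"onig's lemma, there is a solution $\tau$ of the forest $T_1,\dots,T_r$, equal to $a_i$ at the $i$-th root, such that the pins $(T_w,\tau(w))$ at each depth form an admissible list. Using (Y2) in reverse, and (Y1), the same is true for every finite antichain of variables. These rules hold almost surely for all antichains at once, since there are countably many of them and the subtrees below each are independent copies of $T$.

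\emph{Combs.} Fix $j\in\mathcal A$. We define sensitive paths using the sets $V_j(T_w)$ at the children off the path. An \emph{$m$-comb} starting at a variable is a sequence of $m$ moves. Each move follows a sensitive path, possibly of length $0$, to a variable $u$, and selects two distinct children $w,w'$ of $u$. The child $w$ is a \emph{tooth}, and the next move starts at $w'$. The teeth form an antichain.

Sensitivity of a path does not depend on the subtree at its last variable. By the branching property and \eqref{sens}, there is thus a finite constant $C_j$ such that, for every measurable $F\ge0$,
\begin{equation}\label{comb}
\E\sum_{m\text{-combs from the root}}F(T_{w_1},\dots,T_{w_m})=C_j^m\,\E F(T_1,\dots,T_m).
\end{equation}
Here $w_1,\dots,w_m$ are the teeth, and the trees on the right are independent.

Call $u$ a \emph{$j$-defect} if $\tau(u)\notin V_j(T_u)$. By \eqref{ac}, every defect has a child that is a defect. Suppose that $u_0,\dots,u_t$ is a path of defects in which $u_{i+1}$ is the only defect among the children of $u_i$, for each $i<t$. If $u_t$ carries $D$, the set computed at $u_0$ contains $\tau(u_0)$. If $u_t$ carries $V_j(T_{u_t})$, it does not. So the path is sensitive.

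By \eqref{sens}, almost surely no variable starts sensitive paths of all lengths. From any defect we therefore reach, along a sensitive path, a defect with at least two defects among its children. Repeating this, every $j$-defect starts, for every $m$, an $m$-comb whose teeth are all $j$-defects.

\emph{A new clique.} By assumption, for each $j\in\mathcal A$ one of the roots is a $j$-defect. So there are antichains of $N$ such defects for every $N$. Uniform elements of two antichains of size $N$ are comparable with probability at most $2/N$. Taking $N$ large, we find pairwise incomparable variables $u_j$, $j\in\mathcal A$, with $u_j$ a $j$-defect. Take an $m$-comb of $j$-defects starting at each $u_j$, and let $W_m$ be the list of the pins $(T_w,\tau(w))$ at all $M=m|\mathcal A|$ teeth. All its sublists are admissible.

We claim that $(W_m)$ is almost surely spread. Let $Z\subseteq\cT^s$ have measure at most $\eta$, and let $Y$ be the fraction of the $s$-tuples of distinct members of an independent sample of size $M$ that lie in $Z$. Following Hoeffding \cite{Hoe}, write $Y$ as an average of means of $\lfloor M/s\rfloor$ independent indicators. Jensen's inequality gives $\E\,\eta^{-\lfloor M/s\rfloor Y}\le2^{\lfloor M/s\rfloor}$, and so
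\[
\Pr[Y\ge\gamma]\le(2\eta^\gamma)^{\lfloor M/s\rfloor}.
\]
For fixed pairwise incomparable positions $u_j$, the subtrees $T_{u_j}$ are independent. By \eqref{comb}, the expected number of systems of $m$-combs whose teeth have at least a fraction $\gamma$ of their $s$-tuples in $Z$ is at most
\[
(\max_jC_j)^M\,(2\eta^\gamma)^{\lfloor M/s\rfloor}.
\]
This is summable in $m$ if $\eta$ is small enough in terms of $\gamma$ and $s$. There are countably many sets $Z\in\mathcal Z_s$ and countably many choices of positions, so the Borel--Cantelli lemma proves the claim.

Apply Lemma~\ref{limit}, with all the sets $\{T:a\in V_j(T)\}$ included in $\cG$. For each $j\in\mathcal A$, at least a fraction $1/|\mathcal A|$ of $W_m$ lies outside $V_j$. The resulting clique is therefore contained in no $V_j$ with $j\in\mathcal A$. But it lies in a maximal clique, which contradicts Lemma~\ref{maximal}.
\end{proof}

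\paragraph{Step 3: The cycles.}
Now let $\cP$ be random again. Let $H_j$ be the event that $V_j$ is a clique for $y_\cP$; this includes the requirement $y_\cP(\emptyset)=1$. Call phase $j$ \emph{viable} if $\Pr[H_j]>0$ and $\Lambda_j<\infty$. We show that, almost surely,
\begin{equation}\label{formula}
y_\cP(X)=1\iff\text{some viable phase $j$ rejects no cycle of $\cP$, and $V_j$ contains $X$.}
\end{equation}
We use the Mecke formula for Poisson processes \cite{LP}. It implies that a statement holding almost surely for $\cP$ together with finitely many independent decorated cycles also holds almost surely when those cycles are taken out of $\cP$.

Suppose $y_\cP(X)=1$. Remove the finitely many cycles of length at most $\ell$, leaving $\cP_\ell$. By (Y4), these cycles have solutions whose pins, together with $X$, are admissible for $y_{\cP_\ell}$. By Proposition~\ref{product}, all these pins lie in one $V_j$, with $\cP_\ell\in H_j$. Almost surely such a $j$ has $\Pr[H_j]>0$.

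Some $j$ occurs for infinitely many $\ell$, and this phase rejects no cycle of $\cP$. That event has probability $e^{-\Lambda_j}$, so almost surely $\Lambda_j<\infty$. This proves one direction of \eqref{formula}.

Conversely, let $j$ be viable. By (Y4) and (Y1), removing a cycle preserves $H_j$. By (Y4), adding a cycle that $j$ does not reject also preserves $H_j$. Split $\cP$ into two independent Poisson processes: $\cP''$ consists of the cycles rejected by $j$, and $\cP'$ of the others.

The process $\cP''$ is finite, so $\Pr[\cP'\in H_j]\ge\Pr[H_j]>0$. The indicator of $\{\cP'\in H_j\}$ is almost surely unchanged when a point is added to $\cP'$. The Poincar\'e inequality for Poisson processes \cite{LP} bounds the variance of a functional by the integral of its mean squared add-one differences, so this indicator is constant. Hence $H_j$ holds almost surely on the event $\cP''=\emptyset$. This proves \eqref{formula}.

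\paragraph{Step 4: The critical densities.}
Choose a countable dense set of good densities, and a subsequence along which local convergence holds at all of them.

Viability is monotone along each curve. To see this, let $c'=(1-\eps)c$ and $c$ be good densities at which local convergence holds, close enough for Lemma~\ref{thin}(2) to apply. Couple the two limits by the marks. By \eqref{sandwich},
\[
y^{c'}((T_i^\eps,a_i)_i)\ge y^c((T_i^{\eps,t},a_i)_i)\qquad\text{for all }t.
\]
On the event $H_j$ at density $c$, the right side equals $1$ whenever $a_i\in V_j^c(T_i^{\eps,t})$ for all $i$. As $t\to\infty$, these sets increase to $V_j^{c'}(T_i^\eps)$. So $H_j$ holds at $c'$ as well. Passing through intermediate points of the dense set, we conclude that viability at $c$ implies viability at every smaller such density in $J$.

Let $c_j$ be the supremum of the points of the dense set in $J$ at which $j$ is viable, or $\inf J$ if there are none. Let $c\in J$ differ from all the $c_j$. At the points of the dense set near $c$, $q_a$ is the probability of the right side of \eqref{formula}, with one fixed set of phases.

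That event is built from the events ``$j$ rejects no cycle'' and ``$a_i\in V_j(T_i)$''. Under the coupling by marks, each of these is monotone in the density, and each has continuous probability. Since $q_a$ is monotone, it is continuous at $c$. So $c$ is good.

Every further subsequence thus has a subsequence along which Steps 1--3 apply at $c$. By monotonicity, the viable phases there are exactly those with $c<c_j$. The limit does not depend on these choices, so $f_{n,a}$ converges locally to the indicator in \eqref{formula} along the whole subsequence. By Lemma~\ref{endo}, the output of TEST$_{\ell,t}$ approximates the same indicator as $n\to\infty$, then $t\to\infty$, then $\ell\to\infty$. This proves part b.

\subsection*{c. The limiting probability}

Live phases are viable, so $\Lambda_M\le\sum_{j\in M}\Lambda_j<\infty$. The probability that no phase of $M$ rejects any cycle of $\cP$ is $e^{-\Lambda_M}$. Apply inclusion--exclusion to \eqref{formula} with $X$ empty. This completes the proof of Theorem~\ref{main}.\qed

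\begin{proof}[Proof of Corollary~\ref{class}]
For small $c$ the instance is a forest with probability bounded away from zero, and it is then satisfiable. For large $c$ it is unsatisfiable with probability $1-o(1)$, by the first moment method. Indeed, every assignment uses some value $d$ at least $n/|D|$ times, and some relation excludes $(d,\dots,d)$. So the threshold is sharp exactly when every subsequential limit of the satisfiability probability takes only the values $0$ and $1$, except possibly at one density.

Let $c$ be as in part b. A phase with a safe base rejects no cycle. A phase with an unsafe base $B$ rejects a positive mean number of cycles, since with positive probability all variables of a given cycle carry the set $B$. If every live phase has an unsafe base, then with positive probability each of them rejects some cycle. So the limit is $1$ exactly when some live phase has a safe base, and it is positive exactly when some phase is live.

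By \eqref{formula}, the probability in the definition of $c_B$ stays bounded away from zero as $N\to\infty$ exactly when the base of some live phase contains $B$. Bases are closed, and supersets of safe sets are safe. Hence the limit equals $1$ below the left maximum, lies strictly between $0$ and $1$ between the two maxima, and vanishes above the right maximum. This proves the criterion, and items 1 and 2.

For item 3, iterate $B\mapsto\bigcap_{R,i}R_i(B,\dots,B)$ starting from $D$. The $t$-th iterate is the set of values possible at the root of the depth-$t$ tree in which every inner variable has one constraint below it for each $(R,i)$. So the iterates decrease to a closed set. Attaching such trees to a cycle confines its variables to this set, and any values in a closed set extend over any trees. Thus this set is safe exactly when every unicyclic instance is satisfiable.
\end{proof}

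\section{Conclusions}

Over any finite domain, a random instance at linear density loses satisfiability in only two ways. A phase may die, which happens at one of boundedly many densities. Or short cycles may be rejected by all the remaining phases, which a linear-time procedure detects. Coarse thresholds at linear density come only from the second mechanism. This answers the question of \cite{Ist00} about larger domains, and it reduces Molloy's classification problem to a comparison of finitely many critical densities, a comparison that cannot be avoided.

Three questions remain. We have not computed the critical densities or shown that they converge as $n\to\infty$; convergence would remove the subsequences from Theorem~\ref{main}. We do not know whether the comparison in Corollary~\ref{class} is decidable for rational $\mu$. Finally, TEST gives neither a solution nor a refutation, and the cost of finding one within a given phase is open.

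\appendix
\section*{Appendix}
\setcounter{section}{1}\setcounter{lemma}{0}

\begin{prop}\label{local}
Fix $c$, $r$, $K$ and $\eps>0$. There is $t$ with the following property. Let $g_n$ be $[0,1]$-valued functions of $\Phi_n(c)$, invariant under permutations of the variables other than the $r$ roots, and suppose $\sum_ep_e\E|D_eg_n|\le K$. Then there are functions $\varphi_n$ of the $t$-view with $\limsup_n\E|g_n-\varphi_n|\le\eps$.
\end{prop}

\begin{proof}
Let $\xi_e$ be the indicator of $e$ minus $p_e$. A \emph{type} $h$ is a set of constraints, taken up to permutations that fix the roots. Put
\[
Z_h=\sum_{H\text{ of type }h}\ \prod_{e\in H}\xi_e,\qquad x(h)=\#\{\text{non-root variables of }h\}-(k-1)|h|.
\]
The $Z_h$ are orthogonal, and $\E Z_h^2=\Theta(n^{x(h)})$. The quantity $x$ is additive over components. It equals $1$ for a tree with no root. It equals $0$ for a tree with one root and for a unicyclic component with no root. It is negative for every other component.

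By invariance, $g_n=\sum_h\alpha_hZ_h/\|Z_h\|_2$, and
\[
\sum_h|h|\alpha_h^2=\sum_ep_e(1-p_e)\E(D_eg_n)^2\le K.
\]
Discarding the types with $|h|>t:=\lceil K/\eps^2\rceil$ costs at most $\eps$ in $L^2$. Finitely many types remain, and they fall into three cases.

\emph{Case 1: $h$ has a component $h_1$ with $x(h_1)<0$.} Let $h_2$ be the rest of $h$. Sum first over the copies of $h_1$, using $\E|\xi_e|\le2p_e$. For each of them, the sum over disjoint copies of $h_2$ is independent of it and has $L^2$ norm $O(n^{x(h_2)/2})$. So $\E|Z_h|=O(n^{x(h_1)+x(h_2)/2})$. As $g_n$ is bounded, $\alpha_h=O(n^{x(h_1)/2})\to0$.

\emph{Case 2: no component is negative, and some component is a tree with no root.} Fix a constraint $e_0$ of that tree. Up to a constant factor, $Z_h=\sum_e\xi_eU_e$, where $e$ ranges over the possible images of $e_0$. Here $U_e$ is the statistic $Z_{h'}$ of $h'=h-e_0$, with the variables of $e$ as additional roots. It does not involve $\xi_e$. The type $h'$ has no negative component, and $x(h')=x(h)-1$.

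We claim that $\E U_e^4=O(n^{2x(h')})$. A quadruple of copies of $h'$ contributes only if every constraint of its union is covered at least twice. The quadruples whose union has type $u$ contribute $O(n^{x(u)})$ in total. Now $x(u)$ is at most the number of rootless tree components of $u$. Each of these is made of at least two of the $4x(h')$ rootless tree components of the four copies. So $x(u)\le2x(h')$, as claimed.

We have $\E[g_n\xi_eU_e]=p_e(1-p_e)\E[U_eD_eg_n]$, together with $|D_eg_n|\le1$ and $\sum_ep_e=O(n)$. H\"older's inequality gives
\[
|\alpha_h|\le O(n^{-x(h)/2})\Bigl(\sum_ep_e\E|D_eg_n|\Bigr)^{3/4}\Bigl(\sum_ep_e\E U_e^4\Bigr)^{1/4}=O(n^{-1/4}).
\]

\emph{Case 3: every component has $x=0$.} Then $\|Z_h\|_2=\Theta(1)$. Expanding the products writes $Z_h$ as a combination, with bounded coefficients, of the quantities $n^{-x(h')}N(h')$ for $h'\subseteq h$. Here $N(h')$ is the number of copies of $h'$ in the instance.

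Each such $h'$ consists of $x(h')$ rootless trees and a part $h''$ made of rooted trees and unicyclic components. The number of copies of a given tree, divided by $n$, converges in probability to a constant, and choices of copies that overlap are negligible. So $n^{-x(h')}N(h')$ differs from a constant multiple of $N(h'')$ by a quantity tending to $0$ in probability. The count $N(h'')$ is a function of the $t$-view.

By the three cases, the truncated expansion of $g_n$ differs from a function of the $t$-view by a quantity tending to $0$ in probability. Clip that function to $[0,1]$ to obtain $\varphi_n$.
\end{proof}

\end{document}
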